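\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,thm-restate,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\slack}{2^{O(\sqrt{\log\log n})}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\spn}{\mathrm{span}}

\title{Fully-Dynamic Minimum Spanning Forests and\\
Single-Linkage Clustering in $\log^{2+o(1)} n$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dynamic algorithms for single-linkage clustering maintain a minimum spanning
forest (MSF) of the input graph and derive the clustering from it. The best
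known amortized update time for the first step has been $O(\log^4 n)$ since
1998, apart from one improvement by a $\log\log n$ factor.

We give a deterministic fully-dynamic MSF algorithm with amortized update time
$\log^2 n\cdot\slack=\log^{2+o(1)}n$. It rests on a new data structure that
follows the dendrogram through edge deletions and finds each replacement edge
in $\log^{1+o(1)}n$ amortized time. The same structure gives a deterministic
fully-dynamic connectivity algorithm with amortized update time
$\log^{1+o(1)}n$. This improves on the deterministic bound of
$O(\log^2 n/\log\log n)$ and matches the $\Omega(\log n)$ cell-probe lower bound
up to a factor $\log^{o(1)}n$. Finally, we maintain the explicit dendrogram of
a graph under edge deletions in $\log^{1+o(1)}n$ time per edge, whatever its
height.
\end{abstract}

\section{Introduction}\label{sec:intro}

Single-linkage clustering starts from the vertices of a weighted graph and
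repeatedly joins the two clusters connected by the lightest edge. The record of
these joins is the \emph{single-linkage dendrogram} (SLD). It depends only on
the minimum spanning forest (MSF) of the graph~\cite{GR69}. A dynamic
clustering algorithm therefore has two stages: it maintains the MSF, and it
extracts from the MSF what the user wants to see.

The second stage is by now fast. Whether two vertices share a cluster at a
given threshold can be decided in $O(\log n)$ time~\cite{TDS22}. De Man,
Dhulipala, and Gowda~\cite{DDG25} showed how to update an explicit SLD of
height $h$ in $O(h\log(1+n/h))$ time per change to the forest, and that
$\Omega(h)$ pointers may have to change. Their end-to-end bound for graphs is
$O(\log^4 n+h\log(1+n/h))$. The first term is the cost of the MSF. It is paid
however shallow the dendrogram is, and even if no dendrogram is requested.

That term comes from Holm, de Lichtenberg, and Thorup~\cite{HDT01}, and it has
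since been reduced only by a $\log\log n$ factor~\cite{HRW15}. The best lower
bound is $\Omega(\log n)$~\cite{PD06}.

\begin{question}\label{q:msf}
Can the MSF of a fully-dynamic graph be maintained substantially faster than
$\log^4 n$ time per update?
\end{question}

Half of the exponent is spent searching for an edge to replace a deleted one.
When any replacement will do, as in dynamic connectivity, random sampling
lowers the cost of this search from $\log^2 n$ to nearly
$\log n$~\cite{Tho00,HHKPT23}. Sampling does not identify the \emph{lightest}
replacement, however. Without it, even connectivity has remained at
$O(\log^2 n/\log\log n)$~\cite{WN13}.

\begin{question}\label{q:search}
Can replacement edges be found deterministically in nearly logarithmic
amortized time?
\end{question}

\subsection{Our Contributions}

We answer both questions affirmatively. Our results are:
\begin{itemize}[itemsep=0pt]
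\item fully-dynamic MSF in $\log^{2+o(1)}n$ time per update;
\item fully-dynamic connectivity and decremental MSF in $\log^{1+o(1)}n$ time
per update;
\item an explicit SLD of a decremental graph in $\log^{1+o(1)}n$ time per edge.
\end{itemize}
All our algorithms are deterministic and sequential, and all update bounds are
amortized. They run on a word RAM and access the input weights only by
comparisons. Table~\ref{tab:results} compares them with earlier work.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Problem & Prior, deterministic & Prior, randomized & This paper\\
\hline\hline
Fully-dynamic MSF &
$O\big(\frac{\log^4 n\log\log\log n}{\log\log n}\big)$ \cite{HRW15} &
$O\big(\frac{\log^4 n}{\log\log n}\big)$ \cite{HRW15} & $\log^{2+o(1)}n$\\
Decremental MSF & $O(\log^2 n)$ \cite{HDT01} & & $\log^{1+o(1)}n$\\
Fully-dynamic connectivity &
$O\big(\frac{\log^2 n}{\log\log n}\big)$ \cite{WN13} &
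$O(\log n(\log\log n)^2)$ \cite{HHKPT23} & $\log^{1+o(1)}n$\\
\hline
\end{tabular}
\caption{Amortized update times on general graphs. Decremental bounds are per
initial edge.}
\label{tab:results}
\end{table}

\myparagraph{Fully-Dynamic MSF}
The reduction from fully-dynamic to decremental MSF in~\cite{HDT01} loses a
factor $\log^2 n$. It uses $O(\log n)$ structures, each of which may propose a
replacement edge after a deletion, and every rejected proposal must pass
through all the structures again. Our basic structure supports one operation
beyond deletion: it accepts any new edge that does not enter the MSF. We can
therefore arrange the structures in a chain and hand each replacement edge
directly to the next one. This loses only a factor $\log n$ and, together with
the faster search described next, answers Question~\ref{q:msf}.

\begin{restatable}[Fully-Dynamic MSF]{theorem}{thmmsf}\label{thm:msf}
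There is a deterministic algorithm that maintains the MSF of an initially empty
$n$-vertex graph under edge insertions and deletions in $\log^2 n\cdot\slack$
amortized time per update.
\end{restatable}

\myparagraph{Nearly Logarithmic Replacement Search}
We define the \emph{level} of an edge to be the rounded logarithm of the size
of its single-linkage cluster. Deletions can only lower levels. To process a
deletion it suffices to list, in weight order, the edges of a given level that
touch a given cluster. The natural solution stores one minimum per level in
every cluster. It spends $\Theta(\log n)$ time whenever an edge changes level,
and hence $\Theta(\log^2 n)$ time per edge.

Our main technical contribution is the \emph{relay heap}, which avoids this
cost. An edge that loses a comparison inside a cluster does not continue up the
cluster hierarchy. It points to the edge that beat it, and re-enters the
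hierarchy at the level of that edge. We apply this rule to nested ranges of
levels, in such a way that the pointers for a range do not depend on where in
the range its edges lie. A typical level change then affects only a short
range, and costs $\log^{o(1)}n$. This answers Question~\ref{q:search}.

\begin{restatable}[Decremental MSF and Connectivity]{theorem}{thmconn}
\label{thm:conn}
There are deterministic algorithms that maintain
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item the MSF of an $m$-edge graph under any sequence of edge deletions, in
$m\log n\cdot\slack$ total time;
\item a spanning forest of an initially empty graph under edge insertions and
deletions, in $\log n\cdot\slack$ amortized time per update, with connectivity
queries in $O(\log n)$ worst-case time.
\end{enumerate}
\end{restatable}

\myparagraph{Explicit Dendrograms}
Theorem~\ref{thm:msf} immediately improves the end-to-end bound
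of~\cite{DDG25}. When there are only deletions, our structure already contains
the SLD, and the dependence on its height disappears.

\begin{restatable}[Dendrograms of Dynamic Graphs]{theorem}{thmsld}
\label{thm:sld}
The explicit SLD of a graph can be maintained deterministically
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item under insertions and deletions, in
$\log^2 n\cdot\slack+O(h\log(1+n/h))$ amortized time per update, where $h\le n$
bounds the heights of the dendrograms that arise;
\item under deletions from an $m$-edge graph, in $m\log n\cdot\slack$ total
time.
\end{enumerate}
\end{restatable}

\section{Preliminaries}\label{sec:prelims}

\subsection{Single-Linkage Clustering}

Graphs are simple and have $n\ge4$ vertices. Logarithms are binary. We break
ties between weights by insertion time. An edge \defn{touches} a vertex set if
it has an endpoint there.

The \defn{cluster} $C(g)$ of an edge $g$ is the vertex set of the component
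containing $g$ in the subgraph of edges no heavier than $g$. We use this
notion for tree and non-tree edges alike. The nodes of the SLD are the edges of
the MSF, and the parent of $f$ is the lightest edge with exactly one endpoint
in $C(f)$. Two facts follow directly from the definition.
\begin{enumerate}[label=(C\arabic*),itemsep=0pt]
\item If $f$ is lighter than $g$ and $C(f)\cap C(g)\ne\emptyset$, then
$C(f)\subseteq C(g)$.
\item Let $C'(g)$ be the cluster of $g$ after another edge $\{u,v\}$ is
deleted. Then $C'(g)\subseteq C(g)$, with equality unless $C'(g)$ contains
exactly one of $u$ and $v$.
\end{enumerate}
When a tree edge $\{u,v\}$ is deleted, the other tree edges stay in the MSF.
The \defn{replacement edge}, if there is one, is the edge at which $u$ and $v$
first become connected when the remaining edges are added in weight order.

\subsection{The Restricted MSF Problem}

All our results go through the following problem.

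\begin{problem}[Restricted MSF]\label{prob:restricted}
Maintain the MSF of an initially empty graph with two kinds of edges.
\defn{Active} edges have distinct nonnegative integer weights bounded by
$n^{O(1)}$. \defn{Passive} edges form a forest and count as lighter than all
active edges. There are $n^{O(1)}$ operations of the following types.
\begin{itemize}[itemsep=0pt]
\item \textsc{Insert}$(g)$ adds an active edge. It is promised that the
endpoints of $g$ are already connected by lighter edges, or that $g$ is heavier
than every edge present.
\item \textsc{Delete}$(e)$ removes any edge and returns its replacement, if
there is one.
\item \textsc{Link}$(e)$ adds a passive edge between two components. It is
allowed only while there are no active edges.
\end{itemize}
\end{problem}

\subsection{Model and Primitives}

We use a word RAM with $\Theta(\log n)$-bit words and the standard
instructions, including multiplication. Andersson and Thorup~\cite{AT07} give a
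deterministic linear-space structure for $N$ integers from a universe of size
$U$ that supports insertion, deletion, predecessor and successor in
$O(\log\log N\cdot\log\log U/\log\log\log U)$ worst-case time. We store pairs
(list name, key) in one such structure. This gives any number of sorted lists
with $O(\log n)$-bit names and keys, at $O((\log\log n)^2)$ time per
\defn{list operation}.

We also use two standard structures for dynamic forests, each with
$O(\log n)$ time per operation. Link-cut trees~\cite{ST83} support links, cuts,
connectivity queries and path maxima. Euler tour trees~\cite{HK99} keep the
tour of each tree in a balanced search tree, and perform a link or cut by
$O(1)$ splits and joins.

Throughout, let $b=2^{\lceil\sqrt{\log\log n}\,\rceil}$, let $D$ be the least
integer with $b^D\ge\log n$, and let $L=b^D$. Then
\[
\log n\le L\le b\log n \qquad\text{and}\qquad D=O(\sqrt{\log\log n}).
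\]

\section{Relay Heaps: Listing Edges by Level and Weight}\label{sec:relay}

This section does not mention graphs. In the application, nodes will be
clusters and items will be endpoints of edges.

\subsection{Configurations}

A \defn{hierarchy} is a rooted forest whose \defn{nodes} have heights in
$\{0,\dots,L\}$. Each node of height $h<L$ has a parent of height $h+1$, and
the leaves are the nodes of height $0$. We also have a set of \defn{items} with
distinct $O(\log n)$-bit keys; an item with a smaller key is \emph{lighter}.
Each item $\alpha$ sits at a leaf, and is \defn{under} that leaf and all its
ancestors. It has a \defn{level} $\lambda(\alpha)\in\{0,\dots,L-1\}$, and its
\defn{home} is the node of height $\lambda(\alpha)+1$ above it. We require the
following monotonicity condition.
\begin{enumerate}[label=(M)]
\item If $\alpha$ and $\beta$ are under a common node of height at most
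$\min\{\lambda(\alpha),\lambda(\beta)\}$, and $\beta$ is lighter than $\alpha$,
then $\lambda(\beta)\le\lambda(\alpha)$.
\end{enumerate}
For an interval $I$ of levels, an \defn{$I$-item} is an item whose level lies
in $I$.

\begin{definition}
Let $I$ be an interval of levels and $a=\min I$. A \defn{heap for $I$} assigns
a pointer $p_I(\alpha)$ to every $I$-item $\alpha$ so that the following holds
for each node $x$ of height $a$. The lightest $I$-item under $x$ points to $x$,
and every other $I$-item under $x$ points to a lighter $I$-item under $x$.
\end{definition}

A \defn{configuration} consists of a hierarchy, a set of items satisfying (M),
and a heap for the full interval $[0,L)$, called the \defn{base heap}. Parents,
levels, homes and base pointers are stored explicitly. The base heap groups
items by leaf. Our goal is to maintain a heap for every single level $\{i\}$,
which groups the items of level $i$ by their ancestor of height $i$.

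\subsection{Constructing the Heaps}

Divide $[0,L)$ into $b$ equal intervals, divide each of those into $b$ equal
intervals, and so on. We call these intervals \defn{blocks}. A block of depth
$d\in\{0,\dots,D\}$ has length $L/b^d$. We define a heap for every block, from
the top down, starting with the base heap.

Let $J$ be a child of the block $I$, and write $a=\min I$ and $a'=\min J$. The
\defn{owners} for $J$ are the items with levels in $[a,\max J]$ and the nodes
with heights in $[a,a']$. For an owner $o$, define
\[
\nxt(o)=\begin{cases}
\text{the home of } o & \text{if $o$ is an item of level less than $a'$,}\\
\text{the parent of } o & \text{if $o$ is a node of height less than $a'$.}
\end{cases}
\]
In both cases $\nxt(o)$ is an owner. The remaining owners are the $J$-items and
the nodes of height $a'$, and we call them \defn{final}.

Each owner $o$ has a list $Q_J(o)$ of $J$-items, sorted by key. Empty lists are
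not stored. The lists are filled by two rules.
\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item Every $J$-item $\alpha$ is entered in $Q_J(p_I(\alpha))$.
\item If $o$ is not final and $Q_J(o)$ is nonempty, then the first entry of
$Q_J(o)$ is also entered in $Q_J(\nxt(o))$.
\end{enumerate}
Rule (R1) makes sense: $p_I(\alpha)$ is either a node of height $a$ or, by (M),
an $I$-item of level at most $\lambda(\alpha)$, so it is an owner.

A $J$-item $\alpha$ is thus passed along a sequence of lists. It stops in a
list where it is not first, or whose owner is final. Define $p_J(\alpha)$ to be
the predecessor of $\alpha$ in this last list, or the owner of that list if
$\alpha$ is first in it.

\begin{lemma}\label{lem:heap}
The pointers $p_J$ form a heap for $J$.
\end{lemma}
\begin{proof}
Call the node of height $a'$ at or above an owner its \emph{top}. Since
$a\le a'$, an item $\alpha$ and $p_I(\alpha)$ have the same top. So do $o$ and
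$\nxt(o)$. Hence all entries of a list have the same top as its owner.

There are three possibilities for $p_J(\alpha)$. It may be a predecessor in a
list, which is a lighter $J$-item with the same top. It may be a final owner
that is an item. Lists owned by items are filled only by (R1), so this owner is
$p_I(\alpha)$, again a lighter $J$-item with the same top. Otherwise it is the
top of $\alpha$. The lightest $J$-item under a node $x$ of height $a'$ must
therefore point to $x$. No other item does, because only the first entry of
$Q_J(x)$ can point to $x$.
\end{proof}

For each one-level block $\{i\}$, we also keep, for each item or node, a sorted
list of its \emph{heap children}, the items that point to it under
$p_{\{i\}}$. We call the whole collection of lists and pointers a
\defn{relay heap}. It is determined by the configuration.

\subsection{Updating the Heaps}

A \defn{transition} replaces one configuration by another. It is given as a
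list of \defn{changes}. A change creates, deletes or re-parents a node, inserts
or deletes an item, or alters the level, home or base pointer of an item.

A node is \defn{clean} if it exists in both configurations and the following
two conditions hold.
\begin{itemize}[itemsep=0pt]
\item Its subtree is the same in both, with the same items at the same leaves
and the same base pointers.
\item No item that changes level has its old or new home in this subtree.
\end{itemize}
All other nodes of either configuration are \defn{dirty}. Note that an item may
change level while the nodes between its leaf and its homes stay clean. If
$\alpha$ changes level, let $B_\alpha$ be the smallest block containing both
its old and its new level, and let $\spn(\alpha)=|B_\alpha|$.

The next lemma is the reason for the construction. It shows that, among clean
nodes, a level change is felt only at heights in $B_\alpha$.

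\begin{lemma}[Locality]\label{lem:local}
Let $J$ be a child of $I$, and let $x$ be a clean node of height
$h\in[\min I,\min J]$. If the transition changes $Q_J(x)$, then some item
$\alpha$ under $x$ changes level and has $h\in B_\alpha$.
\end{lemma}
\begin{proof}
Let $[0,L)=I_0\supset I_1\supset\dots\supset I_s=J$ be the blocks containing
$J$, so that $I=I_{s-1}$. We claim that $Q_J(x)$ is determined by
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item the subtree of $x$, with its items and base pointers;
\item which items under $x$ have level less than $h$, and their levels;
\item for each item under $x$, which of $I_0,\dots,I_s$ contain its level.
\end{enumerate}
First we show by induction on $t<s$ that these data determine $p_{I_t}$ on the
items under $x$. For $t=0$ this is part of (i). For $t>0$ we have
$\min I_t\le h$, so these items pass only through lists whose owners are in the
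subtree of $x$ or under $x$, and those lists contain only items under $x$.
Rule (R1) for these lists needs $p_{I_{t-1}}$ and (iii). Rule (R2) needs the
subtree and the homes of items of level less than $\min I_t$, which (i) and
(ii) give. Finally, (iii) says which item owners are final. The exact level of
a final owner is never used. This completes the induction.

The list $Q_J(x)$ is fed, directly or indirectly, only by lists of nodes in the
subtree of $x$ and lists of items whose homes are in that subtree. These items
have level less than $h$. So $Q_J(x)$ is determined by $p_I$ under $x$ together
with (i)--(iii), proving the claim.

Since $x$ is clean, (i) and (ii) do not change. If $Q_J(x)$ changes, then some
$I_t$ contains exactly one of the old and new levels of some item $\alpha$
under $x$. Blocks that intersect are nested, so
$J\subseteq I_t\subsetneq B_\alpha$. It follows that $h\in I\subseteq B_\alpha$.
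\end{proof}

\begin{lemma}[Cost of a Transition]\label{lem:transition}
Consider a transition with $k$ changes and $\Delta$ dirty nodes, and let
$Z=k+\Delta+\sum_\alpha\spn(\alpha)$, where the sum is over the items that
change level. The relay heap can be updated in $(L+Z)\cdot\slack$ time.

If no item changes level, the transition may be revealed from the bottom up,
within the same total time. That is, suppose the inserted and deleted items and
the new base pointers are given first. Then the new heap for $\{i\}$ is
available as soon as the new hierarchy and homes are known up to height $i$.
\end{lemma}
\begin{proof}
We process the blocks in preorder, visiting children from left to right. Let
$J$ be a child of $I$. Its \emph{input} consists of the changed pointers
$p_I(\alpha)$ of old or new $J$-items, the items that enter or leave $J$, and
the owners for which $\nxt$ changes, becomes defined, or becomes undefined. The
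last two kinds are read from the list of changes, which we bucket by level and
height. We update $J$ in three steps, allowing an entry to occur twice in a list
while the update is in progress.
\begin{enumerate}[itemsep=0pt]
\item For each input item of the first two kinds, remove its old (R1) entry, if
any, and add its new one, if any.
\item Visit every owner whose list has been modified or whose $\nxt$ has
changed. Visit items first, and then nodes by increasing height, so that each
list is up to date when it is visited. If the first entry or $\nxt$ differs
from its old value, remove the old (R2) entry and add the new one, where these
exist.
\item Remove the pointers of items that left $J$, and repair the others. Suppose
$p_J(\alpha)$ changes, and consider the last list of $\alpha$ in the new
configuration. Either $\alpha$ was just added to that list, or it directly
follows the position of an added or removed entry, or it is first and the
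owner has just become final. So it suffices to examine $O(1)$ entries per list
modification and per input.
\end{enumerate}
For a one-level block we also update the lists of heap children. Let $q_J$ be
the number of nodes $x$ for which the first entry of $Q_J(x)$ differs between
the two configurations. Lists owned by items are modified only in Step~1. Hence
the number of list operations for $J$, and the number of changed pointers
$p_J$, are both $O(|\text{input}|+q_J)$. Scanning the buckets adds $O(|I|)$
time, plus constant time per change at a level or height in $I$.

Fix a depth. A given height or level lies in the parent block of only $b$
blocks $J$ of this depth. Each change is therefore examined by $O(b)$ blocks,
and each dirty node contributes at most $b$ to $\sum_J q_J$. An item is under
at most one clean node of each height. By Lemma~\ref{lem:local}, at most
$\sum_\alpha\spn(\alpha)$ clean nodes contribute, again at most $b$ each.
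Thus $\sum_J q_J\le bZ$.

Let $N_0\le k$ be the number of changed base pointers. For $d\ge1$, let $N_d$
count the list operations and changed pointers at depth $d$. A changed pointer
at depth $d$ is an input to at most two blocks of depth $d+1$. For an absolute
constant $c\ge 2$ we obtain
\[
N_{d+1}\le c\,(N_d+bZ),
\qquad\text{and so}\qquad
\sum_{d=0}^{D}N_d=O(c^D\,b\,Z).
\]
The total time is $O(c^D bZ(\log\log n)^2+bDL)=(L+Z)\cdot\slack$.

For the last statement, observe that processing $J$ uses no node or home above
height $\min J$, and that $\min J$ never decreases along the preorder.
\end{proof}

\section{Restricted MSF in Nearly Logarithmic Time}\label{sec:restricted}

We now solve Problem~\ref{prob:restricted}. Section~\ref{sec:levels} defines
the configuration of a graph. Sections~\ref{sec:insert} and~\ref{sec:delete}
describe the updates, and Section~\ref{sec:cost} bounds their cost.

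\subsection{Levels from Cluster Sizes}\label{sec:levels}

The \defn{level} of an active edge $g$ is the integer $\lambda(g)\in[0,L)$ with
\[
2^{\lambda(g)}<|C(g)|\le 2^{\lambda(g)+1}.
\]
The nodes of height $h$ are the components of the subgraph formed by the
passive edges and the active edges of level less than $h$. The parent of a node
is the node of the next height that contains it. The same vertex set may be a
node at several heights. Each node stores its size and a doubly linked list of
its children, and each active edge stores whether it is a tree edge. The $L+1$
nodes of an isolated vertex are created when the vertex is first used.

An active edge of weight $w$ gives two \defn{twin} items, with keys $2w$ and
$2w+1$. They have the level of the edge and sit at the leaves containing its
two endpoints. They have the same home, which we also call the home of the
edge.

\begin{lemma}\label{lem:nodes}
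Let $x$ be a node of height $h$ that contains an active edge of level less than
$h$, and let $f$ be the heaviest such edge. Then $x=C(f)$, and in particular
$|x|\le2^h$. Every edge of level at least $h$ that touches $x$ is heavier
than $f$.
\end{lemma}
\begin{proof}
The node $x$ is connected by edges no heavier than $f$, so $x\subseteq C(f)$.
By (C1), every active edge that touches $C(f)$ and is lighter than $f$ has
level at most $\lambda(f)<h$. This gives $C(f)\subseteq x$ and the last claim.
\end{proof}

Condition (M) follows. Suppose $\alpha$ and $\beta$ are under a common node of
height at most $\lambda(\alpha)$, and $\lambda(\alpha)<\lambda(\beta)$. The
edge of $\beta$ touches the home of $\alpha$, so Lemma~\ref{lem:nodes} shows
that $\beta$ is heavier than $\alpha$.

\myparagraph{The Base Heap}
The leaves of the hierarchy are the trees of the passive forest. We store the
Euler tour of each at the leaves of a 2--3 tree. The tour includes an element
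for each vertex and one for each item; an item is inserted next to the element
of its vertex. Each node of the 2--3 tree records the number of vertices and
the lightest item below it. The root also records the hierarchy leaf.

The lightest item of a tour points to the hierarchy leaf. Any other item
$\alpha$ points to the item recorded at its lowest ancestor in the 2--3 tree
that does not record $\alpha$. This is a heap for $[0,L)$. Each node of the
2--3 tree accounts for $O(1)$ pointers. Hence a link, a cut, or the insertion or
deletion of an item takes $O(\log n)$ time and changes $O(\log n)$ base
pointers. We can also find all the nodes containing a given vertex in $O(L)$
time.

\subsection{Insertions}\label{sec:insert}

No \textsc{Insert} changes the cluster of an existing edge. Let $g=\{u,v\}$ be
the new edge. We compare the nodes of height $L$ containing $u$ and $v$ to
decide whether $g$ is a tree edge.

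\myparagraph{Non-Tree Edges}
If $u$ and $v$ are connected, then they are connected by edges lighter than
$g$. These edges are passive or have level at most $\lambda(g)$, so the
hierarchy does not change. It remains to compute $\lambda(g)$. Let $x_i$ be the
node of height $i$ containing $u$. Call $i$ \emph{witnessed} if some level-$i$
edge lighter than $g$ touches $x_i$. The heap for $\{i\}$ decides this with one
list operation.

By Lemma~\ref{lem:nodes}, such an edge is joined to $u$ by still lighter edges.
It therefore lies in $C(g)$, and every witnessed $i$ is at most $\lambda(g)$.
Suppose $C(g)$ contains an active edge lighter than $g$, and let $f$ be the
heaviest one. Then $C(g)=C(f)$. Take a path from $u$ that ends with $f$ and
uses no heavier edge. Its first edge of level $\lambda(f)$ shows that
$\lambda(f)=\lambda(g)$ is witnessed. If there is no such $f$, then no level is
witnessed and $C(g)=x_0$. So $\lambda(g)$ is the largest witnessed level if
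there is one, and is determined by $|x_0|$ otherwise.

\myparagraph{Tree Edges}
Otherwise $g$ is the heaviest edge and joins two components $X$ and $Y$, say
with $|X|\le|Y|$. Its level $j$ is determined by $|X|+|Y|$, and
$|X|\le2^j$. The active edges in $X$ have level less than $j$, and those in $Y$
have level at most $j$. We apply the following primitive with $i=L$.

\myparagraph{The Merge Primitive}
\textsc{Merge}$(X,Y,j,i)$ assumes that $X$ is a node at heights $j,\dots,i$,
that $Y$ is a node at heights $j+1,\dots,i$, and that their nodes of height $i$
are siblings unless $i=L$. It also assumes that the nodes of $X$ at heights
$j+1,\dots,i$ are not homes. It deletes those nodes, attaches the node of $X$
at height $j$ to the node of $Y$ at height $j+1$, and updates the sizes. Given
the two nodes of height $i$, this takes $O(i-j)$ time and makes $O(i-j)$
changes.

\medskip
In both cases we finish by inserting the two items of $g$. This is a transition
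with $O(L)$ changes, $O(L)$ dirty nodes and no level changes. A \textsc{Link}
happens when there are no items. It joins two tours and replaces their two
chains of nodes by one, in $O(L)$ time.

\subsection{Deletions}\label{sec:delete}

Deleting a non-tree edge changes no other cluster and no node, so we only
remove its items. Now let $e=\{u,v\}$ be a tree edge. As in~\cite{DDG25}, its
deletion separates a path of the dendrogram into a part for $u$ and a part for
$v$. We will examine only the edges whose levels fall, and $O(1)$ further edges
per level.

Write $C$ and $C'$ for clusters before and after the deletion. Until we say
otherwise, \emph{level} means the level before the deletion. An edge $g\ne e$
of level $i$ is \defn{loose} if $|C'(g)|\le2^i$, that is, if its level must
fall. By (C2), the new cluster of a loose edge contains exactly one of $u$
and~$v$.

The deletion consists of two transitions. The first removes $e$ and splits the
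nodes that fall apart, keeping all levels fixed. It also finds the loose edges
and the replacement edge. Condition (M) survives this transition, because nodes
only shrink. The second transition lowers the loose edges.

\myparagraph{First Transition: Splitting}
If $e$ is passive, cut its tour, split its leaf into two sibling leaves, and
set $i=0$. If $e$ is active, remove its items and set $i=\lambda(e)$. In the
latter case $u$ and $v$ lie in different nodes of height $i$, as otherwise
Lemma~\ref{lem:nodes} would connect them by edges lighter than $e$. Also, no
edge of level less than $\lambda(e)$ is loose. Indeed, a cluster $C(g)$ changes
only if it contains $e$ and $g$ is heavier than $e$, and then
$\lambda(g)\ge\lambda(e)$.

We work upward in rounds. At the start of round $i$, the hierarchy is correct
up to height $i$, and $u$ and $v$ lie in distinct nodes $x_u$ and $x_v$ of
height $i$. Their common parent $K$ has not yet been split. By
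Lemma~\ref{lem:transition}, the updated heap for $\{i\}$ is available.

The round performs two \defn{runs} of Prim's algorithm, one from $u$ and a
symmetric one from $v$. The run from $u$ starts with $S=x_u$ and repeats the
following steps.
\begin{enumerate}[itemsep=0pt]
\item Let $g$ be the lightest level-$i$ edge that touches $S$ and has not been
accepted by this run. If there is none, stop; we say the run \defn{closes}.
\item If $g$ is not loose, stop; we say the run \defn{halts at} $g$.
\item \defn{Accept} $g$ and set $S=C'(g)$.
\end{enumerate}
The set $S$ never contains $v$. The next lemma shows that Step~2 can be decided
by a local test.

\begin{lemma}\label{lem:test}
When the run examines $g$, the set $S$ is a union of nodes of height $i$, and
it is the component of $u$ in the subgraph of remaining edges lighter than $g$.
Let $y$ be the node of height $i$ at the other end of $g$.
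\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $y\subseteq S$, then $C'(g)=S$.
\item If $y\not\subseteq S$ and $g$ is the lightest level-$i$ edge touching
$y$, then $y$ is also a component of that subgraph, and $C'(g)=S\cup y$.
\item In every other case, $g$ is not loose.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two consequences of Lemma~\ref{lem:nodes}, applied to the old hierarchy.
A node of height $i$ that $g$ touches is connected by edges lighter than $g$.
Every edge of level greater than $i$ that touches $K$ is heavier than $g$.

We argue by induction along the run. At the first step, $S=x_u$ is connected by
edges lighter than $g$. At a later step, $S=C'(g^-)$, where the previous edge
$g^-$ fell under (a) or (b). In both cases every level-$i$ edge that touches $S$
and is no heavier than $g^-$ has been accepted. So $g$ is heavier than $g^-$,
and again $S$ is connected by edges lighter than $g$.

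No edge lighter than $g$ leaves $S$. Passive edges and edges of lower level
stay within nodes of height $i$. Lighter edges of level $i$ that touch $S$ have
been accepted and lie inside $S$. Edges of higher level that touch $S$ are
heavier than $g$. This proves the first statement and (a). In case (b), the
same reasoning applies to $y$.

In case (c), $y$ is disjoint from $S$ and is touched by a level-$i$ edge $f$
lighter than $g$. Then $C'(f)\subseteq C'(g)$, and $C'(f)$ is disjoint from
$S$, so $u\notin C'(f)$. If $v\notin C'(f)$, then $C'(f)=C(f)$ by (C2). If
$v\in C'(f)$, then $C'(g)$ contains both $u$ and $v$, and $C'(g)=C(g)$. Either
way $|C'(g)|>2^i$.
\end{proof}

To implement a run, we traverse the heap for $\{i\}$ best-first, without
modifying it. A priority queue starts with the item pointing to $x_u$, if any.
When an item is removed from the queue, we add its lightest heap child and its
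next heavier sibling. Suppose we remove an item of the edge $g$. Twins have
consecutive keys, so case (a) holds exactly when its twin is next in the queue,
and then we remove the twin too. Otherwise, case (b) holds exactly when the twin
points to a node, and that node is $y$. If we accept $g$ in this case, we record
$y$ and add the twin's lightest heap child to the queue. The stored sizes give
$|C'(g)|$ in both cases. A run therefore takes $O(1)$ list operations, plus
$O(1)$ for each accepted edge.

\begin{lemma}\label{lem:round}
In round $i$, every loose edge of level $i$ is accepted by exactly one run.
Moreover:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If a run closes with the set $S$, then $K$ splits into $S$ and
$K\setminus S$.
\item If both runs halt, then the heavier of their halting edges is the
replacement edge. No node above height $i$ splits, and no edge of level greater
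than $i$ is loose.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be a loose edge of level $i$, say with $u\in C'(g)$. Then
$v\notin C'(g)$, so the run from $v$ does not accept $g$. Suppose the run from
$u$ does not accept it either. Take a path of remaining edges that starts at
$u$, ends with $g$, and uses no edge heavier than $g$. By (C1), its active edges
have level at most $i$. Its first unaccepted level-$i$ edge touches the final
set $S$. So the run halted at an edge $f$ no heavier than $g$. But
$u\in C'(f)$, so $C'(f)\subseteq C'(g)$ and $f$ is loose, a contradiction.

For (a), no remaining edge of level at most $i$, and no remaining passive edge,
leaves $S$. The set $S$ is connected by such edges and contains exactly one
endpoint of $e$. Deleting a single edge from $K$ leaves at most two components.

For (b), let the runs from $u$ and $v$ halt at $g_u$ and $g_v$, with $g_u$ at
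least as heavy as $g_v$. The sets $C'(g_u)\ni u$ and $C'(g_v)\ni v$ lie in $K$
and have more than $2^i$ vertices each. By Lemma~\ref{lem:nodes},
$|K|\le2^{i+1}$, so they intersect. Thus $u$ and $v$ are connected by remaining
edges no heavier than $g_u$. They are not connected by edges lighter than $g_u$,
by Lemma~\ref{lem:test} and because $v\notin S$. So $g_u$ is the replacement
edge.

The connecting edges are passive or have level at most $i$, so neither $K$ nor
any ancestor of $K$ splits. Finally, let $g$ have level greater than $i$, and
suppose $C'(g)$ contains $u$ or $v$. Then $C(g)$ meets $C(g_u)$ and is larger,
so $g$ is heavier than $g_u$ by (C1). Hence $C'(g)$ contains both $u$ and $v$,
and $g$ is not loose.
\end{proof}

In case (a) we create a node of height $i+1$ for $S$, with the same parent as
$K$ if $K$ has one, and update the two sizes. We move to the new node the
children of $K$ contained in $S$, and make it the home of the edges accepted by
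the closing run. These are all the level-$i$ edges in $S$, and they number at
least the moved children minus one. We then start round $i+1$, or report that
there is no replacement if $i+1=L$. In case (b) we mark the replacement as a
tree edge and complete the transition.

Let $A$ be the total number of loose edges. The first transition has $O(L+A)$
changes. Every dirty node contains $u$ or $v$, so there are $O(L)$ of them.

\myparagraph{Second Transition: Lowering}
We now give the loose edges their new levels, in the order in which they were
accepted, keeping the hierarchy consistent with the current levels. Let $g$
have old level $i$ and new level $j<i$, and let $S$ and $y$ be as in
Lemma~\ref{lem:test}. When the turn of $g$ comes, the following statements
hold.
\begin{itemize}[itemsep=0pt]
\item Every active edge in $C'(g)$ that is lighter than $g$ already has its new
level, which is at most $j$. Its old level was either less than $i$, or equal
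to $i$, in which case it was accepted earlier in the same run.
\item Every edge $f$ that touches $C'(g)$ and is heavier than $g$ still has
level at least $i$. Its old level was at least $i$ by (C1). It could have been
lowered already only if the other run of round $i$ had accepted it. But then
$C'(f)\supseteq C'(g)$ would contain both $u$ and $v$.
\end{itemize}
If $y\subseteq S$, it follows that $S$ is a node at heights $j+1,\dots,i$, and
lowering $g$ does not change the hierarchy. Otherwise $S$ and $y$ are both nodes
at these heights, and they are siblings at height $i$. The smaller of the two
has at most $2^j$ vertices and is a component of the edges lighter than $g$. Its
active edges lighter than $g$ therefore have level less than $j$. So it is also
a node at height $j$, and its nodes at heights $j+1,\dots,i$ are not homes. We
call \textsc{Merge} with the smaller set as $X$ and the other as $Y$.

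In both cases we then set the level and home of $g$. The node of height $i$ for
$y$ was recorded by the run. The one for $S$ is the starting node of the run or
the survivor of its previous merge. So lowering $g$ takes $O(i-j)$ time and
makes $O(i-j)$ changes.

We pass all these changes to the relay heap as a single transition. A node
whose subtree is altered either is deleted or afterwards contains $u$ or $v$.
The same is true of the old and new homes of the loose edges, and of their
ancestors. Hence the transition has $O(\sum_g(i_g-j_g))$ changes and
$O(L+\sum_g(i_g-j_g))$ dirty nodes, where the loose edge $g$ falls from level
$i_g$ to level $j_g$.

\subsection{Running Time}\label{sec:cost}

An item that falls from level $i$ to level $j$ has span greater than $i-j$. By
Lemma~\ref{lem:transition} and the counts above, every operation takes
\[
\Big(L+\sum_\alpha\spn(\alpha)\Big)\cdot\slack
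\]
time, where the sum is over the items whose levels it lowers.

Now fix an item. Its level never increases. A fall with span $L/b^d$ takes it
from one block of depth $d+1$ to an earlier one, which can happen fewer than
$b^{d+1}$ times. The spans over its whole lifetime therefore sum to at most
\[
\sum_{d=0}^{D-1}b^{d+1}\cdot\frac{L}{b^d}=bDL .
\]
We charge this to the insertion of the item. Since $L\le b\log n$, we have
proved the following lemma.

\begin{lemma}\label{lem:restricted}
Restricted MSF can be solved deterministically in $\log n\cdot\slack$ amortized
time per operation.
\end{lemma}

For decremental MSF, sort the edges, replace each weight by its rank, and
insert the edges in increasing order. For connectivity, use insertion times as
weights, so that every new edge is the heaviest. Restart from the current graph
after every $n^2$ updates, which keeps the weights polynomial and increases the
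cost by a constant factor. Queries are answered by a separate Euler tour tree on
the maintained forest. This proves Theorem~\ref{thm:conn}.

\thmconn*

\section{Fully-Dynamic Minimum Spanning Forests}\label{sec:full}

We now reduce fully-dynamic MSF to $O(\log n)$ instances of Restricted MSF. Each
instance receives $O(1)$ operations per update on average.

\myparagraph{A Chain of Shrinking Graphs}
Let $G(t)$ be the edge set after $t$ updates and $F(t)$ its MSF, with
$G(0)=\emptyset$. An edge that is deleted and inserted again counts as a new
edge. After every $n^2$ updates we start over and insert the current edges, so
we may assume $t<2^R$ with $R=O(\log n)$.

At time $t$, for $0\le j\le R$, define
\[
t_j=2^j\lfloor t/2^j\rfloor,\qquad G_j=G(t_j)\cap G(t),\qquad
F_j=\mathrm{MSF}(G_j).
\]
Then $G(t)=G_0\supseteq G_1\supseteq\dots\supseteq G_R=\emptyset$, and
$|G_j\setminus G_{j+1}|\le2^j$. While $t_j$ is fixed, $G_j$ only loses edges.
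For $j<R$, instance $j$ stores the graph
\[
H_j=F_{j+1}\cup(G_j\setminus G_{j+1}).
\]
Each edge of $G_j\setminus H_j$ is the heaviest edge of a cycle in $G_{j+1}$, so
$\mathrm{MSF}(H_j)=F_j$.

The passive edges of instance $j$ are the surviving edges of $F(t_j)$. They
belong to $F_j$, because deletions never remove another edge from an MSF.
Treating them as lightest therefore does not change the MSF, and instance $j$
maintains exactly $F_j$.

Every active edge of instance $j$ belongs to $G(t_j)$, and we use its rank in
$G(t_j)$ as its integer weight. To compute ranks in $O(\log n)$ time, we keep
the edges in a balanced search tree with subtree sizes, made persistent by path
copying~\cite{DSST89}. We also keep $F(t)$ in a link-cut tree, and keep a log of
the updates and of the edges that enter and leave $F(t)$.

Update $t$ is handled in two steps. First we compute $F(t)$, leaving every $t_j$
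at its old value. Then we advance the $t_j$.

\myparagraph{Computing the New Forest}
An insertion changes no $G_j$. A connectivity query and a path maximum in
$F(t-1)$ give $F(t)$.

A deletion of $e$ is passed through the instances $j=R-1,\dots,0$ in this order.
Suppose $F_{j+1}$ has just gained a replacement edge $r$. Then $r$ was a
non-tree edge of $G_{j+1}$, so its endpoints are joined by lighter edges of the
old forest $F_{j+1}$. All of these edges are still present in instance $j$, so
we may call \textsc{Insert}$(r)$ there. Next, whether or not there was such an
$r$, we call \textsc{Delete}$(e)$ if instance $j$ contains $e$. The instance now
stores the new $H_j$ and has reported the edge gained by $F_j$, if any. At the
end we have $F_0=F(t)$. Each instance has received at most two operations.

\myparagraph{Advancing the Chain}
Let $2^\ell$ be the largest power of two dividing $t$. For each $j\le\ell$, the
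time $t_j$ advances from $t-2^j$ to $t$. For $j<\ell$ the new $H_j$ is $F(t)$.
The new $H_\ell$ is the old one together with the surviving edges inserted in
the last $2^\ell$ updates. We convert each instance $j\le\ell$ as follows.
\begin{enumerate}[itemsep=0pt]
\item Delete all active edges.
\item Delete the passive edges that are not in $F(t)$. Then \textsc{Link} the
missing edges of $F(t)$.
\item If $j=\ell$, \textsc{Insert} the edges of the new $H_\ell$ that are not in
$F(t)$. This is allowed, since passive edges connect their endpoints.
\end{enumerate}
The edges needed in Step~2 entered or left the MSF during the last $2^j$
updates. There are at most $2^{j+1}$ of them, and we find them in the log. The
edges needed in Step~3 are found among those removed in Steps~1 and~2 and those
inserted during the last $2^\ell$ updates. Since $F(t)\subseteq H_\ell$ and
$|F(t)|\ge|F_{\ell+1}|$, Step~3 inserts at most $2^\ell$ edges. Each later update
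adds at most one active edge to an instance, so Step~1 deletes at most
$2^{j+1}$ edges.

Instance $j$ thus receives $O(2^j)$ operations per $2^j$ updates. Ranks,
membership tests and the other bookkeeping take $O(\log n)$ amortized time per
instance and update. Applying Lemma~\ref{lem:restricted} to the $R=O(\log n)$
instances proves Theorem~\ref{thm:msf}.

\thmmsf*

\section{Discussion of Optimality}\label{sec:optimality}

P\u{a}tra\c{s}cu and Demaine~\cite{PD06} proved that fully-dynamic connectivity
and MSF require $\Omega(\log n)$ time per operation in the cell-probe model,
even with amortization and randomization. Theorem~\ref{thm:conn}(b) is therefore
optimal up to the factor $\slack$. In particular, randomization cannot lower the
exponent of $\log n$ in the amortized complexity of connectivity. For any fixed
$\varepsilon>0$, we may also store the spanning forest in Euler tour trees of
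degree $\log^\varepsilon n$, following~\cite{HK99}. This gives the
$O(\log n/\log\log n)$ query time of~\cite{WN13} with
$O(\log^{1+\varepsilon}n)$ amortized update time.

We do not know whether Theorem~\ref{thm:msf} is close to optimal. It is a factor
$\log^{1+o(1)}n$ above the lower bound, and the full logarithm in this gap comes
from the length of the chain in Section~\ref{sec:full}.

For explicit dendrograms, there are forests in which inserting one edge changes
$\Omega(h)$ parent pointers and deleting it changes them
back~\cite{TDS22,DDG25}. So Theorem~\ref{thm:sld}(a) must depend on $h$, and the
per-edge bound of Theorem~\ref{thm:sld}(b) cannot hold in the worst case.

\section{Dynamic SLD Applications}\label{sec:applications}

\myparagraph{Fully-Dynamic Graphs}
Two vertices share a cluster at threshold $\tau$ exactly when the MSF joins them
by a path of maximum weight at most $\tau$. Theorem~\ref{thm:msf} therefore
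supports threshold queries in $O(\log n)$ time with $\log^{2+o(1)}n$ amortized
update time.

Each graph update removes at most one edge from the MSF and adds at most one.
The algorithm of~\cite[Theorem~1.1]{DDG25} updates the explicit SLD of a forest
in $O(h)$ time per insertion and $O(h\log(1+n/h))$ time per deletion. Applying
it to these two changes gives Theorem~\ref{thm:sld}(a). Here $h$ also bounds the
height of the dendrogram between the two changes.

\myparagraph{Decremental Graphs}
Run the decremental algorithm of Section~\ref{sec:restricted}, which uses no
passive edges. For each node $x$, keep a sorted list of the tree edges whose
home is $x$. If $x$ has height $i+1$ and its list is nonempty, then
$|x|\le2^{i+1}$, and the cluster of each listed edge has more than $2^i$
vertices. These clusters intersect pairwise, so they are nested. A cluster
lying between two of them has the same level and home. Hence the SLD parent of
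each listed edge is its successor in the list.

The exception is the last edge $f$, for which $C(f)=x$ by
Lemma~\ref{lem:nodes}. Every edge leaving $x$ has level greater than $i$. Let
$g$ be the lightest edge of level greater than $i$ that touches $x$, if one
exists. Then $x$ is a component of the edges lighter than $g$, and $|C(g)|>|x|$,
so $g$ leaves $x$ and is the parent of $f$. To find $g$, walk up from $x$ to the
first node, say of height $s$, that has an item of level $s$ under it. This node
has the same vertex set as $x$, and by (M) the item pointing to it in the heap
for $\{s\}$ belongs to $g$. If there is no such node, $f$ is a root of the SLD.

During a deletion of $\{u,v\}$, the lists change only by removing the deleted
edge, adding its replacement, and moving the loose tree edges. Each of these
affects $O(1)$ successors. A node that contains neither $u$ nor $v$ keeps its
vertex set, its list and the edges leaving it, so its last edge keeps its
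parent. For the nodes containing $u$ or $v$, we recompute the parents of the
last edges by one top-down pass along each of the two paths. The extra work is
$O(L+A)$ list operations, where $A$ is the number of loose edges, and
Section~\ref{sec:cost} already allows for this. The initial SLD is read off in
the same way with $O(mL)$ list operations. This completes the proof of
Theorem~\ref{thm:sld}.

\thmsld*

\section{Related Work}

\myparagraph{Dynamic MSF}
Frederickson~\cite{Fre85} obtained $O(\sqrt m)$ update time, which
sparsification~\cite{EGIN97} reduced to $O(\sqrt n)$. Holm et al.~\cite{HDT01}
reached $O(\log^4 n)$ by combining a decremental algorithm with a reduction
adapted from Henzinger and King~\cite{HK97}. We keep their principle of paying
for a search by changing the levels of the edges it scans. The work closest to
ours is that of Holm, Rotenberg, and Wulff-Nilsen~\cite{HRW15}, who add
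shortcuts with integer priority queues to the cluster hierarchy and save a
$\log\log n$ factor.

Our chain follows the binary rebuilding schedule of Bentley and
Saxe~\cite{BS80}, and it replaces an older graph by its MSF as
in~\cite{EGIN97}. Graphs nested by time scale also appear in Eppstein's offline
algorithm~\cite{Epp94} and in the recent algorithms of Meierhans, Probst
Gutenberg, and Yeh~\cite{MP25,MPY26}. The latter achieve polylogarithmic
\emph{worst-case} update time using randomization, a guarantee incomparable
with ours.

\myparagraph{Dynamic Connectivity}
Our hierarchy is a cluster forest in the sense of Thorup~\cite{Tho00} and
Wulff-Nilsen~\cite{WN13}, and the search from both endpoints
follows~\cite{WN13}. Pushing edges as far as cluster sizes permit is related to
the blocked cluster forest of De Man et al.~\cite{DDK24}. Thorup~\cite{Tho00}
and Huang et al.~\cite{HHKPT23} use shortcuts over aligned ranges of the
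hierarchy to list the edges of one level in arbitrary order. Our blocks are
inspired by those ranges. Linking the loser of a comparison below the winner is
familiar from tournaments and pairing heaps~\cite{FSST86}. To our knowledge,
using the winner's home to carry the loser past many heights of the hierarchy is
new.

\myparagraph{Dendrograms}
Dhulipala et al.~\cite{DDGG24} compute the SLD of a static tree with optimal
work, and the bounds of~\cite{DDG25} for dynamic forests are worst-case and have
parallel versions. Grouping the nodes of a heap-ordered tree by the logarithm
of their subtree sizes is the rank partition that Georgiadis et
al.~\cite{GKSTW11} use to merge trees. Our levels apply that partition to the
dendrogram, extend it to non-tree edges, and use it for splitting.

\section{Conclusion}

We have reduced the amortized cost of fully-dynamic MSF, and with it the first
stage of dynamic single-linkage clustering, from about $\log^4 n$ to
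$\log^{2+o(1)}n$. We have also determined the deterministic amortized complexity
of dynamic connectivity up to a factor $\log^{o(1)}n$. Both results come from
organizing the replacement search around the dendrogram.

Several questions remain. The factor $\slack$ arises because the number of
changed pointers can grow by a constant factor at each depth of the relay heap,
and it would be interesting to replace it by a power of $\log\log n$. We have
not tried to optimize space or constants, and we do not know a batch-parallel
version with the same work. The main open question is whether fully-dynamic MSF
can itself be maintained in $\log^{1+o(1)}n$ time.

\end{document}
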